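\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\HD}{HD}
\DeclareMathOperator{\BD}{BD}
\newcommand{\hyp}{\HD_{\mathrm{hyp}}}

\begin{document}

\title{The dimension of Julia sets of zero area}
\author{Claude}
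\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if a polynomial has no indifferent cycle, then either its Julia set has positive area, or the hyperbolic, Hausdorff and box dimensions of the Julia set coincide. In particular the last two always agree. No condition is imposed on the critical orbits. The same holds for every quadratic polynomial without a Siegel disk. For a rational map whose Fatou set consists of attracting basins, we show that the hyperbolic and Hausdorff dimensions can differ only if the area which is not absorbed after $n$ iterates stays above a negative power of $\log n$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results.}
The dimension theory of Julia sets has been built mostly under expansion hypotheses on the critical orbits, see subsection~\ref{hist}. Levin, Przytycki and Shen~\cite{LPS} showed that basic facts about Lyapunov exponents need no such hypothesis. They proved in particular that if the Julia set of $z^d+c$ has positive area, then almost all of its points have exponent zero.

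The expanding part of the Julia set $J(f)$ is measured by the \emph{hyperbolic dimension} $\hyp(f)$. This is the supremum of the Hausdorff dimensions of compact forward invariant sets on which $f$ is uniformly expanding. It is also the dimension of the set of points with positive upper Lyapunov exponent, see \cite[Theorem~1.5]{LPS} and~\cite{P3}. Denoting the Hausdorff and box dimensions by $\HD$ and $\BD$, we have
$$\hyp(f)\le \HD(J(f))\le \underline{\BD}(J(f))\le \overline{\BD}(J(f)).$$
The first inequality is strict for the Julia sets of positive area constructed by Avila and Lyubich~\cite{AL2}. Our first two results say that positive area is the only way for the points without expansion to form the larger part of $J(f)$.

\begin{theorem}\label{quad}
Let $f(z)=z^2+c$ be a quadratic polynomial without a Siegel disk. Then either $J(f)$ has positive area, or its box dimension exists and
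\begin{equation}\label{equal}
\hyp(f)=\HD(J(f))=\BD(J(f)).
\end{equation}
\end{theorem}

\begin{theorem}\label{poly}
Let $f$ be a polynomial of degree at least $2$ without indifferent cycles. Then either $J(f)$ has positive area, or \eqref{equal} holds.
\end{theorem}

These statements are counterparts of a theorem of Bishop and Jones on Kleinian groups~\cite{BJ,B}. They cover infinitely renormalizable maps with arbitrary combinatorics, and maps with dense critical orbits. We deduce them from the following estimate, which holds whatever the area of the Julia set. Here $J_\eps$ is the $\eps$-neighborhood of $J=J(f)$.

\begin{theorem}\label{main}
Let $f$ be a polynomial of degree at least $2$ without parabolic cycles and Siegel disks. If $f$ has a Cremer fixed point, assume also that no critical orbit is dense in $J$. Put $h=\hyp(f)$. Then there is $C>0$ such that for all small $\eps$,
$$\area(J_\eps\setminus J)\le \eps^{2-h}\Big(\log\frac1\eps\Big)^{C}.$$
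\end{theorem}

The proofs are completed in Section~\ref{polys}. Consequences for the Poincar\'e series and for the dependence of the dimension on the map are given in Section~\ref{appl}.

\subsection{On rational maps}\label{onrat}
For rational maps we get the same conclusion from a very weak quantitative form of the assumption of zero area.

\begin{theorem}\label{rat}
Let $f$ be a rational map of degree at least $2$ whose Fatou set is a non-empty union of attracting basins, and put $h=\hyp(f)$. Fix a compact forward invariant neighborhood $T$ of the attracting cycles in the Fatou set. Let $a(n)$ be the spherical area of $\{z: f^n(z)\notin T\}$, so that $a(n)$ decreases to the area of $J$. There is $C>0$ such that, in the spherical metric,
\begin{equation}\label{ratest}
\area(J_\eps)\le a(n)+C(\log n)^C\eps^{2-h}\qquad\text{for all } n\ge 3,\ 0<\eps<1.
\end{equation}
Consequently:
\begin{enumerate}
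\item[(a)] either $\HD(J)=h$, or there is $p$ such that $a(n)\ge(\log n)^{-p}$ for all large $n$;
\item[(b)] if $a(n)=O((\log n)^{-p})$ for every $p$, then \eqref{equal} holds.
\end{enumerate}
\end{theorem}

One would like to have \eqref{equal} for every rational map with a Julia set of zero area, and we fall short of this. We do not treat rotation domains, nor parabolic basins in degree greater than $2$. For maps with only attracting basins which are not covered by Theorem~\ref{main}, we do not know how to remove the rate in Theorem~\ref{rat}.

\subsection{On methods of the proof}
Take a point $x$ in an attracting basin, a preimage $w\in f^{-n}(x)$, and put $r=|Df^n(w)|^{-1}$. Suppose that the inverse branch sending $x$ to $w$ extends to a fixed domain which meets $J$. Then a ball of radius comparable to $r$ around $w$ has conformal measure at least of order $r^h$, and this bounds the number of such preimages. The difficulty is that critical values of $f^n$ may be almost dense in the boundary of the basin and block the extension. The telescope argument of~\cite{LPS} deals with critical values at a cost which is subexponential in $n$. This is too much here, since $n$ can be far larger than $\log(1/r)$.

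Instead we continue the branch inside the basin to many disjoint places near its boundary, and show that they cannot all be blocked. For a rational map, the places which get blocked during one dyadic range of times use up a part of the hyperbolic area of the complement of a finite postcritical set. Hence only a power of $\log n$ of them are ever blocked (Lemma~\ref{lem:time}). For a polynomial, each blocked place yields a critical puzzle piece of bounded degree, and each such piece decreases $r$ by a definite factor. Hence only about $\log(1/r)$ places are blocked (Lemma~\ref{lem:size}). No a priori bounds are used.

\subsection{Some motivations and historical remarks.}\label{hist}
For a finitely generated Kleinian group whose limit set has zero area, the Poincar\'e exponent equals the Hausdorff and box dimensions of the limit set~\cite{BJ,B}. For rational maps, $\hyp(f)$ is known to be the least exponent of a conformal measure~\cite{DU1,P1}, and the first zero of the pressure~\cite{P3,PRS}. The pressure only records exponential growth in $n$. It does not tell whether the Poincar\'e series converges above its first zero, and that is what the box dimension depends on.

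Equalities of dimensions were proved for parabolic and geometrically finite maps~\cite{DU2,McM}, under the Collet--Eckmann and summability conditions~\cite{P2,GS}, and under backward contraction or polynomial shrinking~\cite{LS,RS}. The closest result to ours is due to Avila and Lyubich~\cite{AL1}, who proved that zero area implies $\hyp=\HD$ for Feigenbaum maps. We claim no novelty for the case in which all inverse branches extend to a fixed disk centered on the boundary of the basin. That case needs only Sullivan's use of conformal measures~\cite{Su} and Bishop's passage from the Poincar\'e series to the box dimension~\cite{B}.

Other tools are borrowed as well. The tree in Section~\ref{count} is a geometric coding tree, see~\cite{PUZ}. Lemma~\ref{lem:half} is Lyubich's count of inverse branches~\cite{L1}, and the decreasing radii in Lemma~\ref{lem:time} follow Przytycki's shrinking neighborhoods~\cite{P2}. The finite hyperbolic area of punctured spheres was recently used by Ye~\cite{Y} to rule out wandering domains. The pieces of Section~\ref{polys} are those of Branner--Hubbard and Yoccoz, with internal rays as in~\cite{RY}.

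\section{Counting preimages}\label{count}
Let $f$ be a rational map of degree $d\ge2$ whose Fatou set is a non-empty union of attracting basins. Neither $J$ nor $h=\hyp(f)$ changes when $f$ is replaced by an iterate. So we assume that all attracting periodic points are fixed and that $\infty$ is one of them. From now on distances, areas and derivatives are Euclidean, and hyperbolic metrics have curvature $-1$. The letters $C$ and $c$ denote large and small positive constants, which depend only on $f$ and on choices that have been fixed.

By \cite{DU1,P1}, see also \cite{McM,PRS}, there is a probability measure $\mu$ on $J$ such that
$$\mu(f(A))=\int_A|Df|^h\,d\mu$$
for every Borel set $A$ on which $f$ is injective, and $h$ is the least positive exponent with this property. An open set which meets $J$ has an iterate covering $J$, so it has positive measure.

Let $P$ be the closure of the union of the forward orbits of the critical values. Then $\infty\in P$, and $P\setminus J$ is a countable compact set which accumulates only at attracting fixed points. Branches of $f^{-n}$ can be continued along any path in $\C\setminus P$. If the path has bounded length and stays in a fixed compact subset of $\C\setminus P$, then by Koebe's theorem the derivative of the branch changes along it by a bounded factor, independent of $n$.

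Fix an attracting fixed point. Let $\cA$ be its basin, $U$ its immediate basin, and $e\ge2$ the degree of $f:U\to U$. Choose $x\in U\setminus P$ and a closed disk $B_0\subset U\setminus P$ centered at $x$, so small that $f^j(B_0)\cap B_0=\emptyset$ for all $j\ge1$. Put $\cW_n=f^{-n}(x)$ and $\cW=\bigcup_{n\ge0}\cW_n$. For $w\in\cW_n$, let $\phi_w$ be the branch of $f^{-n}$ with $\phi_w(x)=w$, and let
$$r(w)=|\phi_w'(x)|=|Df^n(w)|^{-1}.$$
The sets $\phi_w(B_0)$, $w\in\cW$, are pairwise disjoint, avoid $P$, and lie in a fixed bounded set. By the Koebe $\frac14$ Theorem,
\begin{equation}\label{koebe}
\phi_w(B_0)\supset B(w,c_0r(w))
\end{equation}
with a constant $c_0>0$.

Join $x$ to its $e$ preimages in $U$ by paths $\gamma_1,\dots,\gamma_e$ in $U\setminus P$. For $w\in\cW_n$, let $w^i\in\cW_{n+1}$ be the endpoint of the lift of $\gamma_i$ by $f^n$ which starts at $w$. Repeating this, we define $w^I\in\cW_{n+l}$ for each word $I\in\{1,\dots,e\}^l$. We call these points the \emph{descendants} of $w$ of generation $l$. By uniqueness of lifts, $f(w^I)=(f(w))^I$ if $n\ge1$, and the points $x^I$ are the $e^l$ distinct points of $U\cap\cW_l$. By Koebe's theorem there is $\Lambda\ge2$ such that
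\begin{equation}\label{desc}
\Lambda^{-l}\le \frac{r(w^I)}{r(w)}\le\Lambda^l,\qquad |w^I-w|\le 2\Lambda^l r(w).
\end{equation}

\begin{definition}
Let $D\subset\C$ be a bounded simply connected domain containing $x$. A point $w\in\cW$ is \emph{$D$-good} if $\phi_w$ extends holomorphically to $D$.
\end{definition}

The extension is univalent, and distinct $D$-good points of the same set $\cW_n$ give disjoint images of $D$. Let $n\ge1$ and $w\in\cW_n$. If $w$ is $D$-good, so is $f(w)$. If $f(w)$ is $D$-good and $w$ is not, then $\phi_{f(w)}(D)$ contains a critical value of $f$.

\begin{lemma}\label{lem:half}
There is a finite set $S$, independent of $x$, such that if $D\cap S=\emptyset$, then for every $l$ at least half of the points of $U\cap\cW_l$ are $D$-good.
\end{lemma}

\begin{proof}
Choose $m$ with $(2d-2)\sum_{j\ge m}e^{-j}\le\frac12$, and let $S$ be the set of critical values of $f^m$. Suppose that $y\in U\cap\cW_l$ is not $D$-good. Take the largest $j<l$ such that $y'=f^{l-j}(y)$ is $D$-good. Then $\phi_{y'}(D)$ contains a critical value $v$ of $f$. Since $f^j(v)\in D$, we have $j\ge m$. For each $j$ there are at most $2d-2$ such points $y'$, and each of them accounts for $e^{l-j}$ points $y$.
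\end{proof}

\begin{lemma}\label{lem:count}
Assume that $D$ meets $J$. For all $l\ge0$ and $r>0$, there are at most $C\Lambda^{4l}r^{-h}$ points $w\in\cW$ which satisfy $r\le r(w)<2r$ and have a $D$-good descendant of generation $l$.
\end{lemma}

\begin{proof}
Fix a closed disk $B_1\subset D$ centered on $J$. If $y$ is $D$-good, then by Koebe's theorem and conformality,
$$\phi_y(B_1)\subset B(y,Cr(y)),\qquad \mu(\phi_y(B_1))\ge c\,r(y)^h.$$
So, by \eqref{desc}, each $w$ as in the statement satisfies
$$\mu\big(B(w,C\Lambda^lr)\big)\ge c\Lambda^{-lh}r^h.$$
The disks $B(w,c_0r)$ are disjoint by \eqref{koebe}. Hence no point lies in more than $C\Lambda^{2l}$ of the balls $B(w,C\Lambda^lr)$. Summing over $w$ and using $h\le2$, we get the bound.
\end{proof}

Let $\cT_0$ be a small closed neighborhood of the attracting fixed point which is mapped into its interior, and let $\cT=f^{-m}(\cT_0)$. We take $m$ so large that the interior of $\cT$ contains $P\cap\cA$. We may also require that $\cT$ contain any given compact subset of $\cA$.

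\begin{lemma}\label{lem:cover}
Let $z\in\cA\setminus\cT$ and $f^j(z)\in\cT$. Then there are $n\le j+C$ and $w\in\cW_n$ such that
$$|z-w|\le Cr(w),\qquad r(w)\le C\dist(z,J).$$
\end{lemma}

\begin{proof}
We may assume that $j$ is minimal. Then $f^{j-1}(z)$ belongs to the closure of $f^{-1}(\cT)\setminus\cT$, which is a compact subset of $\cA\setminus P$. This set meets finitely many components of $\cA$. Each of them contains a point of $\cW$ and stays connected when $P$ is removed. So $f^{j-1}(z)$ can be joined to one of finitely many points of $\cW$ by a path of bounded length in a fixed compact subset of $\cA\setminus P$.

Lift this path by $f^{j-1}$, starting at $z$, and let $w$ be the endpoint. By Koebe's theorem, $r(w)$ is comparable to $|Df^{j-1}(z)|^{-1}$ and $|z-w|\le Cr(w)$. The branch of $f^{-(j-1)}$ which sends $f^{j-1}(z)$ to $z$ is univalent on a disk of fixed radius in $\cA$. Hence $\dist(z,J)\ge c\,r(w)$.
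\end{proof}

\section{Proof of Theorem~\ref{rat}}
We keep the notation of Section~\ref{count}. Choose $\xi\in\partial U$ and $\rho>0$ such that $B(\xi,\rho)$ avoids the set $S$ of Lemma~\ref{lem:half}. Choose $x\in B(\xi,\rho/4)$, and put $D=B(\xi,\rho/2)$.

\begin{lemma}\label{lem:time}
For every $N\ge3$ there is $l\le C\log\log N+C$ such that each $w\in\cW_n$ with $n\le N$ has a $D$-good descendant of generation $l$.
\end{lemma}

\begin{proof}
Let $s=\lceil\log_2(N+1)\rceil$, let $l\ge1$, and fix $w\in\cW_n$ with $n\le N$. For $0\le m\le s$ put
$$t_m=\min\{2^m-1,n\},\qquad D_m=B\Big(\xi,\Big(1-\frac{m}{2s}\Big)\rho\Big).$$
Thus $t_0=0$, $t_s=n$ and $D_s=D$. For $0\le j\le n$ put $w_j=f^{n-j}(w)\in\cW_j$. For a word $I$ of length $l$, let $w_j^I$ be the corresponding descendant of $w_j$. Write $\phi^I_j$ for its inverse branch and $r^I_j=r(w_j^I)$. Note that $f(w^I_{j+1})=w^I_j$.

Let $\cI_m$ be the set of words $I$ for which $w^I_{t_m}$ is $D_m$-good. By Lemma~\ref{lem:half}, $\#\cI_0\ge2^{l-1}$. We have to show that $\cI_s$ is not empty.

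\medskip
{\bf Claim.} For $0\le m<s$, the set $\cL=\cI_m\setminus\cI_{m+1}$ has at most $Cs^6l^2$ elements.

\begin{proof}[Proof of the Claim]
We may assume that $\#\cL\ge2$. Let $P'$ be the set of points $f^i(v)$, where $v$ is a critical value and $0\le i\le t_{m+1}$. Since $t_{m+1}+1\le2(t_m+1)$,
\begin{equation}\label{card}
\#P'\le 4d\,(t_m+1).
\end{equation}

Let $I\in\cL$. The point $w^I_{t_m}$ is $D_{m+1}$-good and $w^I_{t_{m+1}}$ is not. So for some $k$ with $t_m\le k<t_{m+1}$, the point $w^I_k$ is $D_{m+1}$-good and $\phi^I_k(u_I)$ is a critical value for some $u_I\in D_{m+1}$. Therefore
$$p^I_j:=\phi^I_j(u_I)\in P'\qquad\text{for all } 0\le j\le t_m.$$
For these $j$ the map $\phi^I_j$ is univalent on $D_m$, and $\dist(u_I,\partial D_m)\ge\rho/(2s)$. Koebe's theorem gives
\begin{equation}\label{near}
|p^I_j-w^I_j|\le Cs^2r^I_j,\qquad \phi^I_j(D_m)\supset B(p^I_j,cs^{-2}r^I_j).
\end{equation}

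Fix $I$ and $j$, take another word $I'\in\cL$, and write $p=p^I_j$, $p'=p^{I'}_j$, $r=r^I_j$. The domains $\phi^I_j(D_m)$ and $\phi^{I'}_j(D_m)$ are disjoint, and $w^I_j$, $w^{I'}_j$ are descendants of the same point. So by \eqref{near} and \eqref{desc},
$$cs^{-2}r\le|p-p'|\le Cs^2\Lambda^{2l}r.$$
Let $Q^I_j=B(w^I_j,c_0r/2)$. By \eqref{koebe} the disk of twice this radius avoids $P$. Thus for $z\in Q^I_j$ we have $c_0r/2\le|z-p|\le Cs^2r$.

The hyperbolic density of $\C\setminus\{0,1\}$ at $\zeta$ is at least $|\zeta|^{-1}(C+|\log|\zeta||)^{-1}$, see~\cite{H}. The surface $X=\C\setminus P'$ is contained in $\C\setminus\{p,p'\}$. So its hyperbolic density at a point $z\in Q^I_j$ is at least
$$\frac{1}{|z-p|\Big(C+\Big|\log\frac{|z-p|}{|p-p'|}\Big|\Big)}\ \ge\ \frac{c}{s^3l\,r}.$$
It follows that $Q^I_j$ has hyperbolic area at least $cs^{-6}l^{-2}$ in $X$.

The points $w^I_j$, with $I\in\cL$ and $0\le j\le t_m$, are distinct. So the disks $Q^I_j$ are pairwise disjoint by \eqref{koebe}. By the Gauss--Bonnet formula the area of $X$ is at most $2\pi\#P'$. With \eqref{card} we obtain
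$$\#\cL\cdot(t_m+1)\cdot cs^{-6}l^{-2}\le 8\pi d\,(t_m+1),$$
which proves the Claim.
\end{proof}

Summing over $m$, we get $\#\cI_s\ge2^{l-1}-Cs^7l^2$. This is positive for some $l\le C\log s+C$ which does not depend on $w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rat}]
It is enough to prove \eqref{ratest} for $h<2$ and small $\eps$. Since $T$ is forward invariant, passing to an iterate does not increase $a(n)$. So we may work in the setting of Section~\ref{count}. Near $J$ the Euclidean and spherical metrics are comparable.

Fix a basin $\cA$ and choose $\cT\supset T\cap\cA$. Let $z\in J_\eps\cap\cA$ and $f^n(z)\in T$. By Lemma~\ref{lem:cover}, $z$ lies in a ball $B(w,Cr(w))$, where $w\in\cW_{n'}$, $n'\le n+C$ and $r(w)\le C\eps$. By Lemmas~\ref{lem:time} and~\ref{lem:count}, at most $C(\log n)^Cr^{-h}$ of these $w$ satisfy $r\le r(w)<2r$. Hence the balls have total area at most
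$$C(\log n)^C\sum_{i:\,2^{-i}\le C\eps}2^{-i(2-h)}\le C(\log n)^C\eps^{2-h}.$$
There are finitely many basins, and the remaining points of $J_\eps$ have area at most $a(n)$. This proves \eqref{ratest}.

Suppose that $a(n)\le(\log n)^{-p}$, and put $\eps=(\log n)^{-p/2}$. Then \eqref{ratest} gives
$$\area(J_\eps)\le\eps^2+C\eps^{2-h-2C/p}.$$
If for every $p$ this applies to arbitrarily large $n$, then $\underline{\BD}(J)\le h$, which proves (a). Under the hypothesis of (b) it applies, for every $p$, to all large $n$. Consecutive values of $\eps$ are comparable, so $\overline{\BD}(J)\le h$.
\end{proof}

\section{Polynomials}\label{polys}
In this Section all maps are polynomials. We write $A_\infty$ for the basin of infinity and $G$ for its Green function, extended by zero to the filled Julia set $K$.

\begin{definition}
A bounded simply connected domain $Y$ is a \emph{piece} for $f$ if:
\begin{enumerate}
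\item[(Y1)] $f^n(\partial Y)\cap Y=\emptyset$ for all $n\ge1$;
\item[(Y2)] there is $R>0$ such that every point of $Y$ lies within distance $R$, in the hyperbolic metric of $Y$, from a point $u\in Y$ with $f^n(u)\notin Y$ for all $n\ge1$.
\end{enumerate}
\end{definition}

A component $V$ of $f^{-n}(Y)$ is called a \emph{pullback of order $n$}. It is simply connected by the maximum principle, and $f^n:V\to Y$ is proper. All pullbacks lie in a fixed bounded set. By (Y1), if two pullbacks intersect, then the one of larger order is contained in the other.

We also need the standard bound for first entries. Let $W$ be a pullback, let $k\ge0$ be the first entry time of a point $y$ into $W$, and let $V$ be the component of $f^{-k}(W)$ containing $y$. The sets $V,f(V),\dots,f^k(V)$ are disjoint. Indeed, if $f^i(V)$ met $f^{i'}(V)$ with $i<i'\le k$, it would be contained in it, and $y$ would enter $W$ at time $k-(i'-i)$. So at most $d-1$ of these sets contain a critical point, and
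\begin{equation}\label{entry}
\deg(f^k:V\to W)\le d^{\,d-1}.
\end{equation}

\begin{lemma}\label{lem:size}
In the setting of Section~\ref{count}, let $Y\supset B_0$ be a piece. Assume that for every $l$ at least half of the points of $U\cap\cW_l$ are $Y$-good. Then there is $C$ such that a point $w\in\cW$ has a $Y$-good descendant of generation $l$ whenever
$$2^l> C\Big(1+l+\log^+\frac1{r(w)}\Big).$$
\end{lemma}

\begin{proof}
Let $w\in\cW_n$, and suppose that no descendant $w^I$ of generation $l$ is $Y$-good. Consider a word $I$ for which $x^I=f^n(w^I)$ is $Y$-good. Pull back $Y$ along the orbit of $w^I$, and let $W_I$ be the first pullback of positive order which contains a critical point. Its order $j_I$ satisfies $l<j_I\le n+l$. The map $f^{j_I}:W_I\to Y$ has degree at most $d$, and
$$f^{j_I-l}(W_I)=\phi_{x^I}(Y).$$
The sets on the right are disjoint for different words. So two of the sets $W_I$ which have the same order are disjoint.

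There are at least $2^{l-1}$ such words and fewer than $d$ critical points in $\C$. Hence some critical point belongs to $M\ge2^{l-1}/d$ of the sets $W_I$, and these have distinct orders. Number them as $W^1\supset\dots\supset W^M$, with orders $j^1<\dots<j^M$. Let $y=w^I$, where $I$ is the word giving $W^M$. Then $f^{n+l-j^M}(y)\in W^M$.

Let $k_i$ be the first entry time of $y$ into $W^i$, so that $k_1\le\dots\le k_M\le n+l-j^M$. Let $V_i$ be the component of $f^{-k_i}(W^i)$ containing $y$. It is a pullback of $Y$ of order $n_i=k_i+j^i$, and
$$n_1<\dots<n_M\le n+l.$$
In particular $V_1\supset\dots\supset V_M$. By \eqref{entry}, $f^{n_i}:V_i\to Y$ has degree at most $d^d$. Let $\varrho_i$ be the hyperbolic density of $V_i$ at $y$.

\medskip
{\bf Claim.} There is $\kappa>1$, depending only on $R$ and $d$, such that $\varrho_{i+1}\ge\kappa\varrho_i$.

\begin{proof}[Proof of the Claim]
Take $u$ as in (Y2), within distance $R$ from $f^{n_i}(y)$. Map $V_i$ and $Y$ conformally onto $\D$, sending $y$ and $u$ to $0$. Then $f^{n_i}$ becomes a Blaschke product of degree at most $d^d$, whose value at $0$ has modulus at most $\tanh(R/2)$. So it has a zero $\zeta$ with
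$$|\zeta|\le\theta:=\tanh(R/2)^{1/d^d}<1.$$
The corresponding point of $V_i$ is mapped to $u$ at time $n_i$. It is therefore outside $Y$ at time $n_{i+1}$, and does not belong to $V_{i+1}$. Thus $\varrho_{i+1}/\varrho_i$ is at least the ratio at $0$ of the hyperbolic densities of $\D\setminus\{\zeta\}$ and $\D$. For $|\zeta|\le\theta$ this ratio is bounded below by a constant greater than $1$.
\end{proof}

Since $V_1$ lies in a fixed bounded set, $\varrho_1\ge c$. On the other hand, $V_M$ contains the pullback of order $n+l$ around $y$, and hence contains $\phi_y(B_0)$. By \eqref{koebe} and \eqref{desc}, $\varrho_M\le C\Lambda^l/r(w)$. Therefore $\kappa^{M-1}\le C\Lambda^l/r(w)$. As $M\ge2^{l-1}/d$, this gives $2^l\le C(1+l+\log^+(1/r(w)))$.
\end{proof}

It remains to find pieces. Call a compact set $\Gamma\subset\overline\C$ a \emph{barrier} for $f$ if $f(\Gamma)\subset\Gamma$ and $\Gamma\cap J$ is a finite, possibly empty, set of repelling fixed points. We require that near each of these points $\Gamma$ be a finite union of arcs, each mapped into itself by the local inverse of $f$.

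\begin{lemma}\label{lem:barrier}
Let $\Gamma$ be a barrier, and let $Y$ be a bounded simply connected domain with $f(\partial Y)\subset\Gamma$ and $\overline Y\cap\Gamma=\emptyset$. Then $Y$ is a piece.
\end{lemma}

\begin{proof}
Property (Y1) is clear. Near a point $\beta\in\Gamma\cap J$, linearization and the invariance of $J$ give $\dist(z,J)\ge c|z-\beta|$ for $z\in\Gamma$. The set $Z=\partial Y\cap J$ is finite, and near each of its points $f$ is a power map in local coordinates. Hence
\begin{equation}\label{john}
\dist(v,J)\ge c\min\{1,\dist(v,Z)\}\qquad\text{for } v\in\partial Y.
\end{equation}

Let $\Gamma^\eta$ be the $\eta$-neighborhood of $\Gamma\setminus J$ in the hyperbolic metric of the Fatou components. It is forward invariant by the Schwarz lemma. This metric dominates a constant multiple of the spherical metric, so $\Gamma^\eta\cap Y=\emptyset$ for small $\eta$. Consequently there is $c_1>0$ with the following property. If $v\in\partial Y\setminus J$ and $|u-v|\le c_1\dist(v,J)$, then $f(u)\in\Gamma^\eta$, and so $f^n(u)\notin Y$ for all $n\ge1$.

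Now take $z\in Y$ and $v_0\in\partial Y$ with $|z-v_0|=\dist(z,\partial Y)=:\delta$. Choose a circle centered at $v_0$, with radius between $\delta/4$ and $\delta/2$, which stays at distance at least $c_2\delta$ from $Z$. Here $c_2>0$ depends only on $\#Z$. The circle meets $\partial Y$, because $\partial Y$ is connected and has diameter at least $2\delta$.

Fix a small constant $c_3>0$. Move from $z$ towards $v_0$ until the circle is reached, and then along the circle up to the first point $u$ with $\dist(u,\partial Y)=c_3\delta$. This path has hyperbolic length at most $C/c_3$ in $Y$. If $v\in\partial Y$ is nearest to $u$, then $\dist(v,Z)\ge(c_2-c_3)\delta$. So $\dist(v,J)\ge c\delta$ by \eqref{john}, where $c$ does not depend on $c_3$ as long as $c_3\le c_2/2$. For small $c_3$ the point $u$ therefore never returns to $Y$, and (Y2) holds.
\end{proof}

\begin{lemma}\label{lem:exist}
Let $f$ be a polynomial without parabolic cycles, and let $S$ be a finite set. In each of the following cases, some iterate of $f$ has a piece $Y$ which avoids $S$ and meets both $J$ and $A_\infty$:
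\begin{enumerate}
\item[(a)] $J$ is disconnected;
\item[(b)] $J$ is connected and all fixed points of $f$ in $\C$ are repelling;
\item[(c)] $f$ has an attracting fixed point in $\C$, with immediate basin $U_0$.
\end{enumerate}
In case {\rm(c)} the piece can be chosen to meet $U_0$ as well.
\end{lemma}

\begin{proof}
In each case we find a barrier $\Gamma$ for an iterate $g$ of $f$. For each $k\ge1$ we then find disjoint bounded simply connected domains $Y$ with $g^k(\partial Y)\subset\Gamma$, which meet the required sets. Their number will tend to infinity with $k$, while the number of those with $\overline Y\cap\Gamma\ne\emptyset$ will stay bounded. For large $k$, one of them avoids $S$ and is a piece for $g^k$ by Lemma~\ref{lem:barrier}. We regard $\infty$ as a point of the sets $\{G\ge\eps\}$.

(a) Take $g=f$, $\Gamma=\{G\ge1\}$, and the components of $\{G<d^{-k}\}$. Each of them meets $K$ and $A_\infty$, and their closures avoid $\Gamma$. Their number tends to infinity, because $K$ has infinitely many components.

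(b) There are $d$ fixed points in $\C$ and only $d-1$ fixed external rays. Let $\alpha$ be a fixed point at which no fixed ray lands. By Douady's theorem \cite[Theorem~18.11]{M}, the rays landing at $\alpha$ form a non-empty finite set of periodic rays. Their number $q$ is thus at least $2$. Let $g$ be an iterate which fixes them, and let $\Gamma$ be the union of $\{G\ge1\}$, these rays and $\alpha$.

Take the components of $\C\setminus g^{-k}(\Gamma)$. They are pullbacks of the $q$ sectors at $\alpha$, so each meets $J$ and $A_\infty$. Their number exceeds $\#g^{-k}(\alpha)$, which tends to infinity. Only the $q$ components adjacent to $\alpha$ have closures which meet $\Gamma$.

(c) Let $\psi:\D\to U_0$ be a Riemann map sending $0$ to the fixed point. The Blaschke product $\psi^{-1}\circ f\circ\psi$ has a repelling fixed point on the unit circle. Its linearizing coordinate gives an arc $\sigma$ in $\D$, which ends there orthogonally to the circle and is invariant under the local inverse. The curve $\psi(\sigma)$ lands at a fixed point $\beta\in\partial U_0$, which is repelling or parabolic by the Snail Lemma; see the proof of \cite[Theorem~18.10]{M}. In our case it is repelling.

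Since $\{\beta\}$ is not a component of $K$, a periodic external ray lands at $\beta$. This is Douady's theorem if $J$ is connected. In general it is \cite[Theorem~1]{LP}, where the ray may be a one-sided limit of smooth rays. The function $G$ is strictly monotone along the ray. Let $g$ be an iterate which fixes the ray, and let $b=\psi^{-1}\circ g\circ\psi$.

Let $\Delta\subset\D$ be a closed disk centered at $0$, of radius close to $1$, which contains all critical values of $b$ in its interior. Shorten $\sigma$ so that it starts on $\partial\Delta$. Choose $\eps>0$ smaller than $G(z)$, and different from all the numbers $d^iG(z)$, $i\in\mathbb Z$, for each escaping critical point $z$ of $g$. Let $\tau$ be the part of the ray on which $G\le\eps$. Then
$$\Gamma=\psi(\Delta\cup\sigma)\cup\{\beta\}\cup\tau\cup\{G\ge\eps\}$$
is a barrier for $g$.

The set $\Delta_k=b^{-k}(\Delta)$ is a closed Jordan disk, and $b^{-k}(\sigma)$ consists of $(\deg b)^k$ disjoint arcs from $\partial\Delta_k$ to the unit circle. Their images under $\psi$ land at points of $g^{-k}(\beta)$, and these points are distinct. Otherwise two of the arcs and an arc in $\psi(\Delta_k)$ would form a Jordan curve in $K$. The inside of this curve would lie in $U_0$, and $\psi$ would have a constant boundary value on an arc of the circle, which is impossible.

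At each landing point attach a lift of $\tau$ by $g^k$, taking at $\beta$ the lift contained in $\tau$. The lifts are disjoint, as $\tau$ contains no critical value of $g^k$. Let $\Omega_k$ be the component of $\{G\circ g^k<\eps\}$ containing $U_0$; it is a Jordan domain by the choice of $\eps$. We have obtained $(\deg b)^k$ disjoint arcs across the annulus $\Omega_k\setminus\psi(\Delta_k)$. They cut it into $(\deg b)^k$ Jordan domains, whose boundaries are mapped into $\Gamma$ by $g^k$. Each of these domains meets $U_0$ and $A_\infty$, and hence $J$. The closed annulus meets $\Gamma$ only in the arc through $\beta$. So only two of the domains have closures which meet $\Gamma$.
\end{proof}

\begin{prop}\label{prop:count}
Let $f$ be as in Theorem~\ref{main}, and let $U$ be a periodic Fatou component. After $f$ is replaced by a suitable iterate, $x\in U$ can be chosen so that for all small $r$,
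$$\#\{w\in\cW: r\le r(w)<2r\}\le r^{-h}\Big(\log\frac1r\Big)^C.$$
\end{prop}

\begin{proof}
By Sullivan's theorem and the classification of periodic components, the Fatou set consists of attracting basins. Suppose first that $f$ has no attracting cycle in $\C$ and has a Cremer fixed point. Then $U=A_\infty$, and no critical orbit is dense in $J$. A closed forward invariant proper subset of $J$ is nowhere dense in $J$. So some disk $D$ centered on $J$ avoids $P$. For $x\in D\cap U$ all points of $\cW$ are $D$-good, and Lemma~\ref{lem:count} applies with $l=0$.

In the other cases Lemma~\ref{lem:exist} applies. If there are attracting cycles in $\C$, we pass to an iterate which fixes all their points and use case (c), with $U_0=U$ if $U$ is bounded. If there are none, we use case (a) or (b). Take for $S$ the set of Lemma~\ref{lem:half}. We obtain an iterate $g$ and a piece $Y$ for $g$ which avoids $S$ and meets $U$ and $J$. Choose $x$ and $B_0$ in $Y$.

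Every iterate of $g$ is an iterate of the map to which Lemma~\ref{lem:half} was applied. So the hypothesis of Lemma~\ref{lem:size} holds for $g$. Thus for small $r$ there is $l\le C\log\log(1/r)$ such that each $w$ with $r(w)\ge r$ has a $Y$-good descendant of generation $l$. Now apply Lemma~\ref{lem:count} to $g$ and $D=Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume that $h<2$. Fix a basin $\cA$. For small $\eps$, Lemma~\ref{lem:cover} shows that $J_\eps\cap\cA$ is covered by the balls $B(w,Cr(w))$ with $r(w)\le C\eps$. By Proposition~\ref{prop:count} their total area is at most
$$C\sum_{i:\,2^{-i}\le C\eps} i^C2^{-i(2-h)}\le C\eps^{2-h}\Big(\log\frac1\eps\Big)^C.$$
It remains to sum over the finitely many basins and to increase $C$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{quad} and~\ref{poly}]
Let $f$ satisfy the hypotheses of Theorem~\ref{main}, and let $J$ have zero area. Then that theorem bounds the area of $J_\eps$ itself, so $\overline{\BD}(J)\le h$ and \eqref{equal} follows. This proves Theorem~\ref{poly}.

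For Theorem~\ref{quad} two cases are left. If $f$ has a parabolic cycle, then the critical point lies in the Fatou set, and it is known that $\BD(J)=\HD(J)$ \cite{DU2} and $\HD(J)=\hyp(f)$ \cite{McM}. If $f$ has a Cremer fixed point, then by a theorem of Dudko and Lyubich~\cite{DL} the critical orbit lies in a compact invariant set, the Mother Hedgehog, on which $f$ is injective. Since $f$ is not injective on $J$, the critical orbit is not dense in $J$, and Theorem~\ref{main} applies.
\end{proof}

\section{Some applications and remarks}\label{appl}
A Julia set of positive area has Hausdorff and box dimension $2$. So the following statement needs no assumption on the area.

\begin{coro}
Let $f$ be as in Theorem~\ref{quad} or Theorem~\ref{main}. Then the box dimension of $J(f)$ exists and equals its Hausdorff dimension. Their common value is $\hyp(f)$ or $2$. If $\hyp(f)<2$, then $J(f)$ has positive area if and only if $\BD(J(f))=2$.
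\end{coro}

Next we identify the exponent of convergence of the Poincar\'e series.

\begin{coro}
Let $f$ be as in Theorem~\ref{main}, and let $x\in A_\infty\setminus P$. The series
$$\Theta_f(x,t)=\sum_{n\ge0}\ \sum_{f^n(w)=x}|Df^n(w)|^{-t}$$
converges for $t>\hyp(f)$ and diverges for $t<\hyp(f)$.
\end{coro}

\begin{proof}
Let $t>h$. By Proposition~\ref{prop:count}, $\Theta_g(y,t)<\infty$ for some iterate $g=f^k$ and some $y\in A_\infty\setminus P$. The set $A_\infty\setminus P$ is connected, so by Koebe's theorem this holds for every $y$ in it. Finally,
$$\Theta_f(x,t)=\sum_{i<k}\ \sum_{f^i(y)=x}|Df^i(y)|^{-t}\,\Theta_g(y,t)<\infty.$$
In the other direction, Sullivan's construction~\cite{Su} gives a conformal measure whose exponent is the exponent of convergence of $\Theta_f(x,\cdot)$. This exponent is therefore at least $h$.
\end{proof}

Hyperbolic sets persist under perturbation, so $\hyp$ is lower semicontinuous~\cite{Sh}. Hence \eqref{equal} gives the following.

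\begin{coro}
Let $f$ be as in Theorem~\ref{quad} or Theorem~\ref{main}, and let $J(f)$ have zero area. Then $g\mapsto\HD(J(g))$ is lower semicontinuous at $f$, in the space of rational maps of the same degree. If in addition $\HD(J(f))=2$, it is continuous at $f$.
\end{coro}

\begin{remark}
Lyubich~\cite{L2} and Shishikura proved that the Julia set of a quadratic polynomial has zero area if the map is at most finitely renormalizable and has no irrationally indifferent cycle. So \eqref{equal} holds for all these maps, with no condition on the recurrence of the critical point.
\end{remark}

\begin{remark}
Let $f$ and $x$ be as in Lemma~\ref{lem:time}, and let $t>h$. Lemmas~\ref{lem:time} and~\ref{lem:count} give
$$\sum_{n\le N}\ \sum_{f^n(w)=x}|Df^n(w)|^{-t}=O\big((\log N)^C\big).$$
The description of $h$ as the first zero of the pressure~\cite{P3,PRS} gives only subexponential growth of these sums. If they were shown to be bounded, for each basin and each $t>h$, then Lemma~\ref{lem:cover} would allow one to replace the rate in Theorem~\ref{rat} by the assumption of zero area.
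\end{remark}

\end{document}
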